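\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}

\begin{document}

\title{Partial Gaussian sums and the Burgess exponent for almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We lower the exponent $3/16$ in Burgess's inequality for the Legendre symbol to almost all prime moduli, with no restriction on the position of the interval. For all primes $p\le P$ with $O(P^{1-\delta})$ exceptions, and for all $M$ and $N$,
\[
\left|\sum_{M<n\le M+N}\Big(\frac np\Big)\right|\le p^{\epsilon}\min\Big\{N^{1/2}p^{3/17},\ p^{20/51}+(pN)^{1/4}\Big\}.
\]
This saves a power of $p$ over both the Burgess and the P\'olya--Vinogradov inequalities whenever $p^{2/5}\le N\le p^{1-\eta}$. For $p^{15/32+\eta}\le N\le p^{1-\eta}$ we obtain a power saving for every non-principal character modulo $p$. The results are unconditional. The main step takes the fourth moment in Burgess's argument past the range allowed by the Weil bound, by means of a large sieve for elliptic curves.
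\end{abstract}

\section{Introduction}
For a non-principal character $\chi$ modulo a prime $p$, consider the largest character sum and the largest partial Gaussian sum of a given length,
\[
S(N,\chi):=\max_{\substack{M\in\mathbb Z\\ N'\le N}}\left|\sum_{M<n\le M+N'}\chi(n)\right|,\qquad
G(L,\chi):=\max_{\substack{\alpha\in\mathbb R\\ L'\le L}}\left|\sum_{n\le L'}\chi(n)e(n\alpha)\right|,
\]
where $e(\alpha)=\exp(2\pi i\alpha)$. The two classical estimates are the P\'olya--Vinogradov inequality $S(N,\chi)\le\sqrt p\log p$ and the inequality of Burgess \cite{Burgess},
\begin{equation}\label{eq:burgess}
S(N,\chi)\ll_{r,\epsilon} N^{1-\frac1r}p^{\frac{r+1}{4r^2}+\epsilon}\qquad(r=2,3,\dots).
\end{equation}
The case $r=2$ reads $N^{1/2}p^{3/16+\epsilon}$. It is responsible for the factor $3/8$ in Bordignon's explicit P\'olya--Vinogradov inequality \cite{Bordignon}.

Much more is now known about sums that start at the origin. Conrey and Iwaniec \cite{C-I} and Petrow and Young \cite{P-Y} replaced $3/16$ by $1/6$ for smoothed initial sums. The zero-free half-plane of \cite{OpenAI} gives $\sum_{n\le N}\chi(n)\ll N^{7/8}p^{\epsilon}$, as noted in \cite{K-P-T}. Neither applies to a general interval. The other work closest to ours is the following.
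\begin{itemize}
\item The factor $p^\epsilon$ in \eqref{eq:burgess} has been refined by Friedlander and Iwaniec \cite{F-I}, by de la Bret\`eche, Munsch and Tenenbaum \cite{B-M-T}, and by Kerr, Punch and Trudgian \cite{K-P-T}, among others. The exponents there are still those of Burgess.
\item Konyagin and Shparlinski \cite{K-S} and Munsch, Shparlinski, Sun and Xiu \cite{M-S-S-X} treat very short intervals for almost all $p$. Their interval is prescribed in advance and may not depend on $p$.
\item The estimate of Montgomery and Vaughan \cite{M-V} for partial Gaussian sums has been made sharp by Gou \cite{Gou} and Robles \cite{Robles}. It saves at most a logarithm.
\end{itemize}

Our aim is to save a power of $p$ on all intervals at once. We say that a bound containing a factor $p^\epsilon$ holds for \emph{almost all primes} if, for each $\epsilon>0$, there is a $\delta>0$ such that it fails for only $O(P^{1-\delta})$ primes $p\le P$. We write $\chi_p$ for the Legendre symbol and $\cP$ for the set of primes in $(P,2P]$, with $P$ large. Implied constants may depend on $\epsilon$ and on other fixed parameters.

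There are two ingredients. The first, and the main one, concerns
\[
W(p,V):=\sum_{x \bmod p}\Big(\sum_{v=1}^V\chi_p(x+v)\Big)^4 .
\]
Estimating each complete sum separately, as Davenport and Erd\H{o}s \cite{D-E} did, gives $W(p,V)\ll pV^2+p^{1/2}V^4$. This has the expected size only for $V\le p^{1/4}$, and that limit is the source of the exponent $3/16$. We find cancellation between the complete sums and reach $V=p^{5/17}$.

\begin{theorem}\label{T4}
For integers $1\le V\le P^{1/3}$ we have
\[
\sum_{p\in\cP}\big|W(p,V)-3pV^2\big|\ll P^2V+P^{3/2+\epsilon}V^{37/10}.
\]
\end{theorem}

The second ingredient follows quickly from large sieve estimates of Heath-Brown and Huxley.

\begin{theorem}\label{TG}
Fix an integer $k\ge1$. For almost all primes $p$ and all $1\le L\le p$ we have
\begin{equation}\label{eq:G1}
G(L,\chi_p)\le p^\epsilon L\big((L/p)^{1/4}+L^{-1/4}\big),
\end{equation}
and, for every non-principal $\chi$ modulo $p$,
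\begin{equation}\label{eq:G2}
G(L,\chi)\le p^\epsilon L\big((L/p)^{\frac1{2k}}+(pL)^{\frac1{6k}}L^{-1/3}\big).
\end{equation}
\end{theorem}

From Theorem \ref{T4} we deduce our main result.

\begin{theorem}\label{TB}
For almost all primes $p$ and all $1\le N\le p$ we have
\[
S(N,\chi_p)\le N^{1/2}p^{3/17+\epsilon}\qquad\text{and}\qquad G(N,\chi_p)\le N^{1/2}p^{3/17+\epsilon}.
\]
\end{theorem}

For longer intervals we also use Theorem \ref{TG}.

\begin{theorem}\label{TPV}
For almost all primes $p$ and all $1\le N\le p$ we have
\[
S(N,\chi)\le
\begin{cases}
p^\epsilon\big(p^{20/51}+(pN)^{1/4}\big)&\text{for }\chi=\chi_p,\\[1ex]
p^\epsilon\big(p^{27/64}+(pN)^{5/18}\big)&\text{for every non-principal }\chi \bmod p.
\end{cases}
\]
Moreover, for each $0<\eta<1$ there is a $\delta>0$ such that $S(p^{1-\eta},\chi)\le p^{1/2-\delta}$ for every non-principal $\chi$ modulo $p$, for all but $O(P^{1-\delta})$ primes $p\le P$.
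\end{theorem}

As far as we know, these are the first power savings over \eqref{eq:burgess} that hold on every interval for the Legendre symbol modulo infinitely many primes. They fall short of what one would like in two ways. A thin set of primes is left out, and the length $p^{1/4}$ at which \eqref{eq:burgess} becomes trivial is not lowered.

Section \ref{S4} contains the proof of Theorem \ref{T4}. In Section \ref{SB} we insert it into Burgess's argument and obtain the first bound of Theorem \ref{TB}. Section \ref{SG} deals with partial Gaussian sums. In Section \ref{OP} we choose the parameters, prove Theorem \ref{TPV} and compare the exponents.

\section{Fourth moment result for the Legendre symbol}\label{S4}
For an elliptic curve $E/\mathbb Q$ of conductor $N_E$, write $L(E,s)=\sum a_E(n)n^{-s}$. Put $\lambda_E(n)=a_E(n)/\sqrt n$ if $(n,N_E)=1$, and $\lambda_E(n)=0$ otherwise. Then $|\lambda_E(n)|\le d(n)$, where $d$ is the divisor function. Both $N_E$ and $\lambda_E$ depend only on the isogeny class of $E$ over $\mathbb Q$.

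We need two known results. The first is due to Kenku \cite{Kenku}.

\begin{theorem}\label{Kenku}
An isogeny class over $\mathbb Q$ contains at most $8$ elliptic curves, up to isomorphism.
\end{theorem}

The second combines modularity \cite{Wiles,BCDT}, the isogeny theorem \cite{Faltings}, Rankin--Selberg theory \cite{Jacquet} and the conductor bound of \cite{B-H}. See also \cite[Chapter 5]{I-K}.

\begin{theorem}\label{RS}
Let $E,E'$ be elliptic curves over $\mathbb Q$ that are not isogenous over $\mathbb Q$. Then $L(s,E\times E')$ is an Euler product of degree $4$, with local parameters of modulus at most $1$, whose factor at a prime $\ell\nmid N_EN_{E'}$ is
\[
(1-\ell^{-2s})^{-1}\sum_{j\ge0}\lambda_E(\ell^j)\lambda_{E'}(\ell^j)\ell^{-js}.
\]
It is entire of finite order. It satisfies a functional equation under $s\mapsto1-s$, with gamma factor $(2\pi)^{-2s}\Gamma(s)\Gamma(s+1)$ and conductor at most $(N_EN_{E'})^2$.
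\end{theorem}

\subsection{Reduction to elliptic curves}
Let $\cU$ be the set of triples $\mathbf u=(u_1,u_2,u_3)$ of distinct non-zero integers in $[-V,V]$. To $\mathbf u\in\cU$ attach the curve
\[
E_{\mathbf u}:\quad y^2=(z+u_1u_2)(z+u_1u_3)(z+u_2u_3).
\]

\begin{lemma}\label{lem:red}
Let $V\le P^{1/3}$ and $p\in\cP$. Each $E_{\mathbf u}$ is an elliptic curve of conductor $O(V^6)$ with good reduction at $p$. There are integers $0\le\nu(\mathbf u)\le V$, independent of $p$, such that
\[
W(p,V)=3pV^2-\sqrt p\sum_{\mathbf u\in\cU}\nu(\mathbf u)\lambda_{E_{\mathbf u}}(p)+O(pV).
\]
\end{lemma}

\begin{proof}
Up to sign, the differences of the roots of the cubic are
\[
u_1(u_2-u_3),\qquad u_2(u_1-u_3),\qquad u_3(u_1-u_2).
\]
Their product $D$ satisfies $0<|D|\le8V^6$, and the discriminant is $16D^2$. As $p>2V$, the reduction at $p$ is good. If a prime $\ell\ge5$ divides exactly one of the differences, the reduction at $\ell$ is multiplicative. If it divides two, then it divides all three, so $\ell^3\mid D$, while its exponent in the conductor is at most $2$. The exponents of $2$ and $3$ in a conductor are bounded. Hence the conductor is $O(|D|)$.

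Expand $W(p,V)$ as the sum over $v_1,\dots,v_4\le V$ of
\[
\sum_{x\bmod p}\chi_p\big((x+v_1)(x+v_2)(x+v_3)(x+v_4)\big).
\]
There are $3V^2-2V$ quadruples whose entries are equal in pairs, and each contributes $p+O(1)$. Each of the other $O(V^3)$ quadruples with a repeated entry contributes $O(1)$, because $\sum_x\chi_p((x+a)(x+b))=-1$ for $a\not\equiv b$.

If the $v_i$ are distinct, put $u_i=v_i-v_4$. Substitute $x+v_4=1/t$ and then $z=u_1u_2u_3t$. The complete sum becomes
\[
\sum_{t\ne0}\chi_p\Big(\prod_{i=1}^3(1+u_it)\Big)=-1+\sum_{z}\chi_p\big((z+u_1u_2)(z+u_1u_3)(z+u_2u_3)\big),
\]
which equals $-1-a_{E_{\mathbf u}}(p)$. Let $\nu(\mathbf u)$ count the quadruples that give $\mathbf u$. Since $V^3\le p$, the formula follows.
\end{proof}

\subsection{Partition into isogeny classes}
Isogenous curves have the same traces, so we must check that they are rarely repeated in our family. For an isogeny class $\cC$, let $R(\cC)$ be the number of $\mathbf u\in\cU$ with $E_{\mathbf u}\in\cC$. The proof below counts points on a special conic; general estimates of this type are due to Heath-Brown \cite{HB2}.

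\begin{lemma}\label{lem:iso}
We have $\sum_{\cC}R(\cC)^2\ll V^{3+\epsilon}$.
\end{lemma}

\begin{proof}
The curve $E_{\mathbf u}$ has Legendre parameter
\[
t(\mathbf u)=\frac{u_1(u_2-u_3)}{u_2(u_1-u_3)}\in\mathbb Q\setminus\{0,1\}.
\]
A $j$-invariant corresponds to at most $6$ parameters. By Theorem \ref{Kenku}, at most $48$ values of $t(\mathbf u)$ occur in one class. Let $\rho(t)$ be the number of $\mathbf u\in\cU$ with $t(\mathbf u)=t$. Cauchy's inequality gives $\sum_\cC R(\cC)^2\le48\sum_t\rho(t)^2$.

For $1\le Y\le V$, let $\rho^*(t,Y)$ count only those $\mathbf u$ that are primitive and have $|u_i|\le Y$. Write $t=m/n$ in lowest terms, so that $|m|,|n|\le2V^2$. Put $(c_1,c_2,c_3)=(m,-n,n-m)$. These integers are non-zero and pairwise coprime, and the equation $t(\mathbf u)=t$ reads
\[
c_1u_2u_3+c_2u_1u_3+c_3u_1u_2=0.
\]
For a primitive solution, the greatest common divisors $w_1=(u_2,u_3)$, $w_2=(u_1,u_3)$ and $w_3=(u_1,u_2)$ are pairwise coprime. We may therefore write
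\[
u_1=d_1w_2w_3,\qquad u_2=d_2w_1w_3,\qquad u_3=d_3w_1w_2,
\]
and then
\[
c_1d_2d_3w_1+c_2d_1d_3w_2+c_3d_1d_2w_3=0.
\]
The definitions of $w_2$ and $w_3$ show that $d_1$ is coprime to $d_2d_3w_1$. Thus $d_1\mid c_1$, and likewise $d_2\mid c_2$ and $d_3\mid c_3$. So there are $O(V^\epsilon)$ choices for the $d_i$. With $e_i=c_i/d_i$ we have $e_1w_1+e_2w_2+e_3w_3=0$.

Fix the $d_i$ and dyadic ranges $Z_i/2<w_i\le Z_i$. The point $(w_1,w_2)$ lies in a lattice of determinant $|e_3|$. If the rectangle $[-Z_1,Z_1]\times[-Z_2,Z_2]$ contains two independent points of this lattice, then it contains $O(Z_1Z_2/|e_3|)$ of its points in all. Otherwise there is at most one primitive positive solution $\mathbf w$. The same holds for the other two pairs of indices. Taking the geometric mean, the number of $\mathbf w$ is
\[
\ll1+\frac{(Z_1Z_2Z_3)^{2/3}}{|e_1e_2e_3|^{1/3}}\ll1+\frac{Y}{|c_1c_2c_3|^{1/3}},
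\]
since $(w_1w_2w_3)^2|d_1d_2d_3|=|u_1u_2u_3|\le Y^3$. Hence
\[
\rho^*(t,Y)\ll V^\epsilon\big(1+Y|c_1c_2c_3|^{-1/3}\big).
\]
The left side is non-zero for only $O(Y^3)$ values of $t$. As $c_1+c_2+c_3=0$, the two largest of the $|c_i|$ are comparable, and so
\[
\sum_t|c_1c_2c_3|^{-2/3}\ll\sum_{h\le4V^2}h^{-4/3}\sum_{s\le h}s^{-2/3}\ll\log2V.
\]
It follows that $\sum_t\rho^*(t,Y)^2\ll V^\epsilon Y^3$. Finally $\rho(t)=\sum_{g\le V}\rho^*(t,V/g)$, and Minkowski's inequality gives
\[
\Big(\sum_t\rho(t)^2\Big)^{1/2}\ll V^\epsilon\sum_{g\le V}(V/g)^{3/2}\ll V^{3/2+\epsilon}.\qedhere
\]
\end{proof}

\subsection{The large sieve estimate}
The next lemma is a form of the large sieve of Duke and Kowalski \cite{D-K}. Inequalities of this shape appear in Thorner and Zaman \cite{T-Z}. We include a proof because the power of $Q$ determines our final exponent.

\begin{lemma}\label{lem:LS}
Let $\cF$ be a set of pairwise non-isogenous elliptic curves over $\mathbb Q$ of conductor at most $Q$. For $X\ge1$ and complex numbers $b_n$,
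\[
\sum_{E\in\cF}\Big|\sum_{n\le X}b_n\lambda_E(n)\Big|^2\ll(QX)^\epsilon\big(X+Q^2|\cF|\big)\sum_{n\le X}|b_n|^2.
\]
\end{lemma}

\begin{proof}
We prove the dual inequality. By positivity,
\[
\sum_{n\le X}\Big|\sum_{E}\beta_E\lambda_E(n)\Big|^2\le3\sum_{m,n\ge1}e^{-m^2n/X}\Big|\sum_E\beta_E\lambda_E(n)\Big|^2=3\sum_{E,E'}\beta_E\overline{\beta_{E'}}\,T(E,E'),
\]
where
\[
T(E,E')=\frac1{2\pi i}\int_{(2)}\Phi(s)\Gamma(s)X^s\,ds,\qquad \Phi(s)=\zeta(2s)\sum_{n\ge1}\frac{\lambda_E(n)\lambda_{E'}(n)}{n^s}.
\]
The divisor bound gives $T(E,E)\ll X^{1+\epsilon}$. For $E\ne E'$, Theorem \ref{RS} gives
\[
\Phi(s)=L(s,E\times E')\prod_{\ell\mid N_EN_{E'}}\frac{L_\ell(s,E\times E')^{-1}}{1-\ell^{-2s}}.
\]
The finite product is holomorphic for $\Re s>0$. On $\Re s\ge\epsilon$ each of its factors is $O_\epsilon(1)$, so the product is $O(Q^\epsilon)$. By the functional equation and the Phragm\'en--Lindel\"of principle,
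\[
L(s,E\times E')\ll\big(Q(1+|s|)\big)^{2+\epsilon}\qquad(0\le\Re s\le2).
\]
Moving the line of integration to $\Re s=\epsilon$, we get $T(E,E')\ll Q^{2+2\epsilon}X^\epsilon$. The lemma follows from $(\sum|\beta_E|)^2\le|\cF|\sum|\beta_E|^2$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{T4}}
Choose signs $\sigma_p=\pm1$ so that
\[
\Sigma:=\sum_{p\in\cP}\Big|\sum_{\mathbf u\in\cU}\nu(\mathbf u)\lambda_{E_{\mathbf u}}(p)\Big|=\sum_{\mathbf u\in\cU}\nu(\mathbf u)A(E_{\mathbf u}),\qquad A(E)=\sum_{p\in\cP}\sigma_p\lambda_E(p).
\]
Let $\cF$ contain one curve from each isogeny class that occurs. Then $|\cF|\ll V^3$, and we may take $Q\ll V^6$. Thus $Q^2|\cF|\ll V^{15}\le P^5$.

The sum $A(E)$ is too short for Lemma \ref{lem:LS}. We raise it to a power, in the manner of Linnik and of \cite{D-K}. By the Hecke relations, $\lambda_E(p_1)\cdots\lambda_E(p_5)$ is a sum of $O(1)$ terms $\lambda_E(n)$, each with $p_1\cdots p_5/n$ the square of an integer. Hence
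\[
A(E)^5=\sum_{n\le(2P)^5}b_n\lambda_E(n),
\]
with $b_n$ independent of $E\in\cF$. Here $b_n$ vanishes unless $n$ is a product of $5-2j$ primes of $\cP$ for some $j\in\{0,1,2\}$, and in that case $b_n\ll P^j$. So $\sum|b_n|^2\ll P^5$, and Lemma \ref{lem:LS} gives
\[
\sum_{E\in\cF}|A(E)|^{10}\ll P^{10+\epsilon}.
\]
By H\"older's inequality and Lemma \ref{lem:iso},
\[
\Sigma\le V\Big(\sum_\cC R(\cC)^{10/9}\Big)^{9/10}\Big(\sum_{E\in\cF}|A(E)|^{10}\Big)^{1/10}\ll V^{37/10}P^{1+\epsilon}.
\]
Theorem \ref{T4} now follows from Lemma \ref{lem:red}. \qed

\section{Burgess bound for almost all primes}\label{SB}
We run Burgess's argument in the inductive form of Friedlander and Iwaniec \cite{F-I}, keeping the fourth moment as a hypothesis.

\begin{lemma}\label{lem:B}
Let $V$ be an integer with $1\le V\le p^{1/3}$, and let $K\ge1$. If $W(p,V)\le KpV^2$, then for all $N\ge1$
\[
S(N,\chi_p)\le B(N):=CK^{1/4}N^{1/2}(p/V)^{1/4}\log p,
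\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
We bound the sum over $M<n\le M+N$ by induction on $N$. For $N\le32V$ the trivial bound is enough, since $V^{1/2}\le(p/V)^{1/4}$. For $N\ge\sqrt{pV}$ the P\'olya--Vinogradov inequality is enough. In the remaining range put $U=\lfloor N/(16V)\rfloor$, so that $U\ge N/(32V)$ and $2NU<p$.

For $u\le U$ and $v\le V$, shifting the interval by $uv$ changes the sum by at most $2B(N/16)=B(N)/2$. Averaging over $u$ and $v$ gives
\[
\Big|\sum_{M<n\le M+N}\chi_p(n)\Big|\le\frac1{UV}\sum_{x\bmod p}I(x)\Big|\sum_{v\le V}\chi_p(x+v)\Big|+\frac{B(N)}2,
\]
where $I(x)$ counts the pairs with $n\equiv xu \pmod p$, $M<n\le M+N$ and $1\le u\le U$.

We have $\sum I(x)=NU$, while $\sum I(x)^2$ counts the solutions of $n_1u_2\equiv n_2u_1\pmod p$. For fixed $u_1,u_2$, the integer $n_1u_2-n_2u_1$ lies in an interval of length less than $p$, so it is determined. This leaves at most $1+N(u_1,u_2)/\max(u_1,u_2)$ pairs $n_1,n_2$. Therefore $\sum I(x)^2\ll NU\log p$.

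By H\"older's inequality, the first term on the right is
\[
\ll\frac{(NU)^{1/2}(NU\log p)^{1/4}(KpV^2)^{1/4}}{UV}\ll N^{1/2}\Big(\frac{Kp\log p}V\Big)^{1/4}.
\]
The implied constants are absolute, so this is at most $B(N)/2$ when $C$ is large enough.
\end{proof}

\subsection{Proof of the first bound in Theorem \ref{TB}}
Take $V=\lfloor P^{5/17}\rfloor$. Then $P^{3/2}V^{37/10}\le P^2V^2$, and Theorem \ref{T4} gives
\[
\sum_{p\in\cP}W(p,V)\ll P^{2+\epsilon/2}V^2.
\]
So $W(p,V)\le p^{1+\epsilon}V^2$ for all but $O(P^{1-\epsilon/2})$ primes of $\cP$. For these primes, Lemma \ref{lem:B} gives
\[
S(N,\chi_p)\ll N^{1/2}p^{3/17+\epsilon/4}\log p
\]
for all $N$. Summing the exceptional sets over dyadic ranges completes the proof. \qed

\section{Partial Gaussian sums}\label{SG}
\subsection{Passing between the two sums}
The Fourier expansion of $\chi$ exchanges character sums of length $N$ with partial Gaussian sums of length $p/N$. The parameter $H$ below accounts for the sharp ends of the interval.

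\begin{lemma}\label{lem:dual}
Let $\chi$ be non-principal modulo $p$. For integers $1\le H,N\le p$ we have
\begin{equation}\label{eq:d1}
G(N,\chi)\ll\frac{N\log p}{\sqrt p}\,S(\lceil p/N\rceil,\chi)
\end{equation}
and
\begin{equation}\label{eq:d2}
S(N,\chi)\ll S(H,\chi)+\sqrt p\log p\max_{1\le L\le p}\frac{G(L,\chi)}L\min\Big\{1,\frac{LN}p\Big\}\min\Big\{1,\frac p{HL}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
We use
\[
\chi(n)=\frac1{\tau(\overline\chi)}\sum_{a\bmod p}\overline\chi(a)e(an/p),\qquad|\tau(\overline\chi)|=\sqrt p,
\]
together with the kernel
\begin{equation}\label{eq:K}
K_J(\theta)=\sum_{n=1}^Je(n\theta)=\frac{e((J+\frac12)\theta)-e(\theta/2)}{2i\sin\pi\theta}.
\end{equation}
Let $N'\le N$. Then
\[
\sum_{n\le N'}\chi(n)e(n\alpha)=\frac1{\tau(\overline\chi)}\sum_{a}\overline\chi(a)K_{N'}(\alpha+a/p),
\]
where we take $-1/2<\alpha+a/p\le1/2$. For $|\theta|\le1/2$ we have
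\[
|K_{N'}(\theta)|+N^{-1}|K_{N'}'(\theta)|\ll\min\{N,1/|\theta|\}.
\]
Split the range of $a$ into blocks of $\lceil p/N\rceil$ consecutive integers, one of which may be shorter. On the $j$th block away from $-p\alpha$, the kernel has size and total variation $O(N/(1+j))$. Partial summation on each block gives \eqref{eq:d1}.

For \eqref{eq:d2}, note that the sum over $M<n\le M+N'$ differs by at most $2S(H,\chi)$ from its average over the shifts $1,\dots,H$. This average equals
\[
\frac1{\tau(\overline\chi)}\sum_{0<|a|<p/2}\overline\chi(a)e(aM/p)K_{N'}(a/p)\frac{K_H(a/p)}H.
\]
Consider the terms of one sign with $L/2<|a|\le L$, where $L<p$ is a power of $2$. For $J=N'$ and for $J=H$, use the first form of \eqref{eq:K} if $J\le p/L$ and the second form otherwise. The function $1/\sin(\pi|a|/p)$ is decreasing in $|a|$, and it is at most $p/L$. By partial summation, these terms contribute
\[
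\ll p^{-1/2}G(L,\chi)\min\{N,p/L\}\min\{1,p/(HL)\}.
\]
Summing over $L$ gives \eqref{eq:d2}.
\end{proof}

Inserting the first bound of Theorem \ref{TB} into \eqref{eq:d1} proves the second.

\subsection{Proof of Theorem \ref{TG}}
We quote two estimates. Part (a) is due to Heath-Brown \cite[Corollary 2]{HB}. Part (b) is the large values theorem of Huxley \cite{Huxley}; see \cite[Theorem 9.18]{I-K}.

\begin{theorem}\label{LV}
Let $D(\chi)=\sum_{n\le X}a_n\chi(n)$ and $A=\sum|a_n|^2$.
\begin{itemize}
\item[(a)] The sum of $|D(\chi)|^2$ over the real primitive characters of conductor at most $Q$ is
\[
\ll(QX)^\epsilon(Q+X)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|.
\]
\item[(b)] The number of primitive characters of conductor at most $Q$ with $|D(\chi)|\ge Z$ is
\[
\ll(QX)^\epsilon\big(AXZ^{-2}+Q^2A^3XZ^{-6}\big).
\]
\end{itemize}
\end{theorem}

Since $G(L,\chi)$ is non-decreasing in $L$, it is enough to treat the $O(\log P)$ powers of two $L\le4P$. Put $F(\alpha)=\sum_{n\le L}\chi(n)e(n\alpha)$. The sum up to $L'\le L$ equals $\int_0^1F(\alpha+\theta)K_{L'}(-\theta)\,d\theta$. Also $\max|F'|\le2\pi L\max|F|$, by Bernstein's inequality. Hence
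\[
G(L,\chi)\ll(\log2L)\max_\alpha|F(\alpha)|\ll(\log2L)\max_{1\le j\le8L}|F(j/8L)|.
\]
Fix one of these $8L$ points $\alpha$. Then $F(\alpha)^k=\sum_{n\le L^k}a_n\chi(n)$, where the $a_n$ do not depend on $\chi$ and satisfy $|a_n|\le d(n)^k$.

For \eqref{eq:G1}, apply Theorem \ref{LV}(a) to $F(\alpha)^2$. There are $O(L^2\log2L)$ pairs $n_1,n_2\le L^2$ whose product is a square. So the number of $p\in\cP$ for which $|F(\alpha)|\ge Y$, with $\chi=\chi_p$, is
\[
\ll P^{\epsilon/2}(P+L^2)L^2Y^{-4}.
\]
We take $Y=P^{\epsilon/2}L\big((L/P)^{1/4}+L^{-1/4}\big)$.

For \eqref{eq:G2}, apply Theorem \ref{LV}(b) to $F(\alpha)^k$. The number of $p\in\cP$ for which $|F(\alpha)|\ge Y$ for some non-principal $\chi$ is
\[
\ll P^{\epsilon/2}\big(L^{2k}Y^{-2k}+P^2L^{4k}Y^{-6k}\big).
\]
We take $Y=P^{\epsilon/2}L\big((L/P)^{\frac1{2k}}+(PL)^{\frac1{6k}}L^{-1/3}\big)$.

In both cases the count is $O(P^{1-\epsilon/2}/L)$. Summing over $\alpha$ and $L$, we discard $O(P^{1-\epsilon/2}\log P)$ primes of $\cP$. The others satisfy $G(L,\chi)\ll Y\log P$ for every $L$, which proves the theorem. \qed

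\section{Optimization and comparison}\label{OP}
We now prove Theorem \ref{TPV}. We will use the inequality $\min\{1,x\}\le x^c$, valid for $0\le c\le1$.

Insert \eqref{eq:G1} into \eqref{eq:d2}, and bound $S(H,\chi_p)$ by Theorem \ref{TB}. For almost all primes this gives
\[
S(N,\chi_p)\ll p^\epsilon\big(H^{1/2}p^{3/17}+p^{1/2}H^{-1/4}+(pN)^{1/4}\big).
\]
With $H=\lfloor p^{22/51}\rfloor$, the first two terms are both of size $p^{20/51}$. This is the first assertion.

In the same way, \eqref{eq:G2} gives, for every non-principal $\chi$,
\[
S(N,\chi)\ll S(H,\chi)+p^{1/2+\epsilon}\Big(H^{-\frac1{2k}}+p^{\frac1{6k}}(N/p)^{\frac13-\frac1{6k}}\Big).
\]
We make two choices of the parameters.
\begin{itemize}
\item Take $k=3$ and $H=\lfloor p^{15/32}\rfloor$, and bound $S(H,\chi)$ by \eqref{eq:burgess} with $r=2$. The first two terms are $O(p^{27/64+\epsilon})$ and the last is $p^\epsilon(pN)^{5/18}$. This is the second assertion.
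\item For $N\le p^{1-\eta}$, take $k=\lceil2/\eta\rceil$ and $H=\lfloor p^{1/3}\rfloor$, and use $S(H,\chi)\le H$. The last term is at most $p^{1/2-\eta/6+\epsilon}$. Choosing $\epsilon$ small in terms of $\eta$ gives the final assertion. \qed
\end{itemize}

It remains to compare the exponents. Write $N=p^\theta$. For $\theta\ge2/5$ and $r\ge2$, the exponent in \eqref{eq:burgess} exceeds that of Theorem \ref{TB} by
\[
\theta\Big(\frac12-\frac1r\Big)+\frac{r+1}{4r^2}-\frac3{17}\ \ge\ \Big(\frac1{2r}-\frac3{20}\Big)^2+\frac7{6800}.
\]
So Theorem \ref{TB} improves on every case of \eqref{eq:burgess} in this range, and Theorem \ref{TPV} improves on the P\'olya--Vinogradov inequality for every $\theta<1$. The table lists exponents $\kappa$ such that $S(p^\theta,\chi)\ll p^{\kappa+\epsilon}$. Its last two columns hold for almost all primes.

\begin{center}
\def\arraystretch{1.25}
\begin{tabular}{|c|c|c|c|}
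\hline
$\theta$ & Burgess or P\'olya--Vinogradov & every $\chi$ & $\chi_p$\\
\hline\hline
$2/5$ & $17/45$ & $17/45$ & $32/85$\\ \hline
$1/2$ & $7/16$ & $27/64$ & $20/51$\\ \hline
$5/8$ & $1/2$ & $65/144$ & $13/32$\\ \hline
$3/4$ & $1/2$ & $35/72$ & $7/16$\\ \hline
\end{tabular}
\end{center}

Shorter intervals would require the $2r$th moment for some $r\ge3$. The curves that appear there have genus $r-1$, and we have no counterpart of Theorem \ref{RS} for them.

\end{document}
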